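\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\title{On the equation $R(y)\,y'^2+\{y,z\}=R(z)$, where $R$ is a rational function and $y$ is an algebraic function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rational functions $R$ for which this equation has infinitely many algebraic solutions, and we bound the number of solutions for all other $R$. It follows that a Schwarzian equation whose Riccati equation has no algebraic solution fails to be $\omega$-categorical exactly when it is pulled back from an arithmetic Fuchsian group. We also treat autonomous equations of any order, and we extend the theorems of Ritt and of Becker and Bergweiler on differential transcendence from rational to algebraic functions.
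\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection{Motivation}

Write $\{y,t\}=y'''/y'-\frac32(y''/y')^2$ for the Schwarzian derivative. For $R\in\C(z)$ consider the equation
\begin{equation}\label{e1}
\{y,t\}+R(y)\,y'^2=0 .
\end{equation}
It is called \emph{$\omega$-categorical} if only finitely many solutions are algebraic over the differential field $\C\langle y\rangle$ generated by one solution. Freitag and Scanlon \cite{FS} showed that the equation of the modular function $j$ is strongly minimal and geometrically trivial but not $\omega$-categorical. This disproved a conjecture attributed to Lascar. Casale, Freitag and Nagloo \cite{CFN} then proved the following.

\begin{quote}
Let (\ref{e1}) be the equation of a Hauptmodul of a Fuchsian group $\Gamma$ of the first kind and of genus zero. It fails to be $\omega$-categorical if and only if $\Gamma$ is arithmetic.
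\end{quote}

They asked whether arithmetic Fuchsian groups account for every geometrically trivial strongly minimal set that is not $\omega$-categorical. Most equations (\ref{e1}) do not come from any Fuchsian group: the monodromy may be dense, and there may be apparent or irregular singularities. Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{B1,B2} extended strong minimality and triviality to such equations, and they studied the generic triangle equation in detail. To our knowledge $\omega$-categoricity has remained undecided for general $R$. We answer the question affirmatively for the whole class (\ref{e1}).

A second motivation is older. Ritt \cite{R} found the differentially algebraic Poincar\'e functions of rational maps. Becker and Bergweiler \cite{BB} did the same for all solutions of the equations of Schr\"oder, B\"ottcher and Abel; see also \cite{BZ,Ca}. These results concern rational maps, and the arguments rely on their global dynamics. We obtain the classification for algebraic functions, where new solutions appear.

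The method comes from Lysenko's paper \cite{L} on the equation $f\circ p=g\circ q$. He lets the group generated by several Galois groups act on one large field and studies the stabilizer of a place. He then finds a subgroup of a Galois group that is normal in the whole group, and reads the answer from the fixed field. We follow this plan with a normal subgroup generated by inertia groups.

\subsection{Formulation of the problem}

A substitution $z\mapsto y(z)$ takes solutions of (\ref{e1}) to solutions if and only if
\begin{equation}\label{e2}
R(y)\,y'^2+\{y,z\}=R(z).
\end{equation}
Let $N(R)$ be the number of nonconstant algebraic solutions of (\ref{e2}), with different branches counted separately. The problem is to find all $R$ with $N(R)=\infty$. Equation (\ref{e2}) has also been studied in mathematical physics as a condition for the existence of modular equations \cite{AM}.

\subsection{Main result}

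There are two evident sources of infinitely many solutions.

\begin{example}\label{x1}
Let $\xi(z)$ be a nonconstant algebraic function with values in the additive group, the multiplicative group or an elliptic curve. Let $dw$ be the pull-back by $\xi$ of a nonzero invariant differential, and put $R=\{w,z\}+c\,w'^2$ with $c\in\C$. If $R$ is rational, every translation of the group gives a solution of (\ref{e2}).
\end{example}

\begin{example}\label{x2}
Let $J$ be a Hauptmodul of an arithmetic Fuchsian group and $\varphi$ a nonconstant rational function. Define $w(z)$ by $J(w)=\varphi(z)$ and put $R=\{w,z\}$. Every element of the commensurator of the group gives a solution of (\ref{e2}).
\end{example}

We prove that \emph{$N(R)$ is finite, with an explicit bound, unless $R$ is as in Example \ref{x1} or Example \ref{x2}.}

\begin{remark}
Unramified correspondences on hyperbolic curves are classified by Margulis's theorem, as Mochizuki observed \cite{Mo}. This does not apply directly here. In Example \ref{x2} the solutions ramify over the critical values of $\varphi$, and their branch points fill up infinite orbits. The main step is to recover $\varphi$ from $R$.
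\end{remark}

\subsection{Organization}

Section \ref{S1} states the results on an arbitrary curve, and Section \ref{S2} introduces the group and the graph on which it acts. In Section \ref{S3} we remove the ramification by means of a group-theoretic lemma, whose proof is postponed to Section \ref{S7}. The three theorems are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

\subsection{Conventions}

We fix an algebraic closure $\Omega$ of $\C(z)$. A \emph{function field} is a finitely generated subfield $F\ne\C$ of $\Omega$ containing $\C$. Its \emph{model} is the corresponding compact Riemann surface. Places are trivial on $\C$, and a place of $\Omega$ determines a point on the model of each function field. The upper half-plane is $\HH$. Fuchsian groups are assumed to have finite covolume.

\section{Formulation of results}\label{S1}

A \emph{projective connection} $Q$ assigns to each nonconstant $x\in\Omega$ an element $Q_x\in\Omega$ in such a way that
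\begin{equation}\label{e3}
Q_x=Q_y\,(dy/dx)^2+\{y,x\}.
\end{equation}
The difference of two projective connections is a quadratic differential. Let $F$ be a function field with model $X$. We say that $Q$ is \emph{defined on $X$} if $Q_x\in F$ for all nonconstant $x\in F$. A point of $X$ is a \emph{pole of order $m$} if $Q_x$ has a pole of order $m$ there, where $x$ is a local parameter. The other points are \emph{regular}.

Put $U=\Gal(\Omega/F)$ and
$$G_Q=\{g\in\Aut(\Omega/\C)\mid g(Q_x)=Q_{gx}\text{ for all }x\}.$$
If $Q$ is defined on $X$, then $U\subset G_Q$, and we put $N(Q)=[G_Q:U]$. For $X=\PP$ and $Q_z=R$, the map $gU\mapsto g(z)$ is a bijection onto the nonconstant algebraic solutions of (\ref{e2}). So $N(Q)=N(R)$ in this case.

\begin{description}
\item[Definition.] $Q$ is \emph{flat} if $Q_x=\{w,x\}+c\,(dw/dx)^2$, where $c\in\C$ and $dw$ is as in Example \ref{x1}. It is \emph{arithmetic} if there are an arithmetic Fuchsian group $\Gamma$ and a nonconstant map from $X$ to the compactification of $\Gamma\backslash\HH$ such that $Q_x=\{w,x\}$, where $w$ is the pull-back of the coordinate on $\HH$.
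\end{description}

\begin{theorem}\label{t1}
Let $Q$ be defined on a compact Riemann surface $X$ of genus $g_X$, with poles of orders $m_1,\dots,m_s$. If $Q$ is flat or arithmetic, then $N(Q)=\infty$. Otherwise
\begin{equation}\label{e4}
N(Q)\le\max\Bigl\{42\,(2g_X-2+s),\ \sum_{m_i>2}(m_i-2)\Bigr\},
\end{equation}
and $G_Q=\Gal(\Omega/F_0)$ for a function field $F_0\subset F$.
\end{theorem}

In the last case the solutions are the branches of one relation $\varphi(y)=\varphi(z)$. Such correspondences are called finitary in \cite{Be}; see also \cite{PS}. To apply Theorem \ref{t1} to equation (\ref{e1}) we need the following known result. It is used nowhere else.

\begin{description}
\item[Theorem A \cite{CFN,B1,B2}.] Suppose that the Riccati equation $u'+u^2+R/2=0$ has no algebraic solution. Then the set of nonconstant solutions of (\ref{e1}) is strongly minimal and geometrically trivial. If a solution $y_2$ is algebraic over $\C\langle y_1\rangle$ for a solution $y_1$, then it is algebraic over $\C(y_1)$.

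\item[Corollary.] Under this hypothesis, (\ref{e1}) fails to be $\omega$-categorical if and only if $R$ is as in Example \ref{x2}. For every other $R$, the right side of (\ref{e4}) bounds the number of solutions algebraic over $\C\langle y\rangle$.
\end{description}

The next theorem shows that equations of higher order give nothing new, as long as the relations between solutions involve no derivatives. Let $y$ be an element of a differential field over $\C$ with $y'\neq0$. Identify $\Omega$ with the algebraic closure of $\C(y)$. Two elements have the \emph{same type} if they satisfy the same algebraic differential equations over $\C$.

\begin{theorem}\label{t2}
Suppose that $y$ is differentially algebraic over $\C$ and that infinitely many elements of $\Omega$ have the same type as $y$. Then the corresponding substitutions preserve a flat or arithmetic projective connection $Q$.

Suppose in addition that the type of $y$ is minimal. Then $\{y,t\}+Q_y\,y'^2\in\C$. If this type is also orthogonal to the constants, then $Q$ is arithmetic.
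\end{theorem}

\begin{remark}
We do not settle the question of \cite{CFN} for all strongly minimal sets. Theorem \ref{t2} does not cover relations that involve derivatives or nonconstant parameters. For the equations (\ref{e1}), Theorem A excludes such relations between pairs of solutions over $\C$.
\end{remark}

Now let $f(z)=az^d+\dots$, with $a\ne0$ and $d\ge1$, be a power series algebraic over $\C(z)$. There are three classical normal forms.
\begin{description}
\item[(S)] If $d=1$ and $a$ is not a root of unity, there is a formal series $\sigma=z+\dots$ with $\sigma\circ f=a\sigma$.
\item[(B)] If $d\ge2$, there is a series $\sigma=bz+\dots$, $b\neq0$, with $\sigma\circ f=\sigma^d$.
\item[(A)] If $d=a=1$ and $f\ne z$, there is a formal solution of $\sigma\circ f=\sigma+1$. It is the sum of a Laurent series with a pole and a constant multiple of $\log z$.
\end{description}

\begin{theorem}\label{t3}
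The series $\sigma$ is differentially algebraic if and only if either it is algebraic, or one of the following holds for some $r\in\Q_{>0}$.
\begin{enumerate}
\item We are in case {\rm(S)}, and $z$ is algebraic over the field generated by one of
$$\exp(\alpha\sigma^r),\qquad \wp(\alpha\sigma^r+\beta),\qquad J(\mu(\sigma^r)).$$
Here $\alpha\ne0$ and $\beta$ are constants, $J$ is a nonconstant automorphic function for an arithmetic Fuchsian group, and $\mu$ is a M\"obius map with $\mu(0)\in\HH$.
\item We are in case {\rm(B)}, and $z$ is algebraic over $\C(j(\alpha\sigma^r))$, where $\alpha\neq0$ and $j(q)=q^{-1}+744+\dots$.
\end{enumerate}
\end{theorem}

The automorphic functions do occur. The series $f$ with $f(1/j(q))=1/j(q^d)$ is algebraic and falls under (B). A branch of a modular correspondence at a point of complex multiplication gives an example of (S).

All three theorems rest on one statement. Let $F_1$ be a function field with model $X_1$, and let $g\in\Aut(\Omega/\C)$. The model $C_g$ of the compositum $F_1\cdot gF_1$ has two maps $p_1,p_2$ to $X_1$, induced by the inclusion and by $g$. We call $C_g$ \emph{\'etale on} a Zariski open set $Y\subset X_1$ if $p_1^{-1}(Y)=p_2^{-1}(Y)$ and both maps are unramified over $Y$.

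\begin{proposition}\label{p1}
Let $Q$ be defined on $X$, and let $G\subset G_Q$ be generated by $U$ and finitely many elements. Then there are a function field $F_0\subset F$, a finite Galois extension $F_1/F_0$ and a nonempty Zariski open set $Y\subset X_1$ with the following properties: $\Gal(\Omega/F_0)\subset G$, and $C_g$ is \'etale on $Y$ for every $g\in G$.
\end{proposition}

\section{An algebraic set-up}\label{S2}

Give $\Aut(\Omega/\C)$ the group topology in which the groups $\Gal(\Omega/F')$, for $F'$ a function field, are compact open subgroups and form a base at the identity. Groups of this kind go back to Piatetski-Shapiro and Shafarevich \cite{PSh}. A subgroup containing $U$ is compact if and only if $U$ has finite index in it.

Every compact open subgroup $V$ equals $\Gal(\Omega/\Omega^V)$, and $\Omega^V$ is a function field. Indeed, $V\cap U$ contains an open normal subgroup $V'$ of $V$. The field $\Omega^{V'}$ is finite over $F$, and Artin's theorem applies to the finite group $V/V'$ acting on it. Note also that a noncompact open subgroup fixes no nonconstant element of $\Omega$.

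Let $G$ be generated by $U$ and $g_1,\dots,g_k$. We identify a coset $gU$ with the embedding $v=g|_F\colon F\to\Omega$, and we write $\iota$ for the inclusion. Join $gU$ to $ghU$ whenever $h\in Ug_i^{\pm1}U$ for some $i$. This makes $\mathcal G=G/U$ a connected locally finite graph on which $G$ acts transitively (compare \cite{Kr}). The stabilizer of $v$ is $U_v=\Gal(\Omega/vF)$.

Let $P$ be a place of $\Omega$ and $G_P$ its stabilizer in $G$. Pulling $P$ back by $v$ gives a point $\pi_P(v)\in X$. We have $\pi_{gP}(gv)=\pi_P(v)$. Call $\pi_P(\mathcal G)\subset X$ the \emph{class} of $P$.

\begin{lemma}\label{l1}
The fibres of $\pi_P$ are the orbits of $G_P$. Two places whose classes meet are conjugate under $G$, and so they have the same class.
\end{lemma}

\begin{proof}
Suppose that $\pi_P(v)=\pi_{P'}(v')$, and choose $g\in G$ with $gv=v'$. The places $P$ and $g^{-1}P'$ agree on $vF$, so $g^{-1}P'=uP$ for some $u\in U_v$. Then $gu$ takes $v$ to $v'$ and $P$ to $P'$. This proves both assertions.
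\end{proof}

Put $I_v(P)=U_v\cap G_P$. This is the inertia group of $\Omega/vF$ at $P$. For any two vertices, $I_v(P)\cap I_{v'}(P)$ has finite index in $I_v(P)$.

\begin{lemma}\label{l2}
Let $G\subset G_Q$. If $\pi_P(v_1)$ and $\pi_P(v_2)$ are regular points, then $I_{v_1}(P)=I_{v_2}(P)$.
\end{lemma}

\begin{proof}
Embed $\Omega$ in a field of Puiseux series so that $P$ becomes the usual valuation. Let $x_i$ be the image under $v_i$ of a local parameter at $\pi_P(v_i)$. Since $Q$ is $G$-invariant and the point is regular, $Q_{x_i}$ is a power series in $x_i$. Hence there is a power series $w_i=x_i+\dots$ in $x_i$ with $\{w_i,x_i\}=Q_{x_i}$.

By (\ref{e3}), $\{w_2,x_1\}=\{w_1,x_1\}$, so $w_2$ is a M\"obius function of $w_1$. Both vanish at $P$, so $w_2=\alpha w_1/(1+\beta w_1)$. It follows that $\C((x_1))=\C((x_2))$. Thus $v_1F$ and $v_2F$ have the same closure in $\Omega$ for the topology of $P$. An element of $I_{v_i}(P)$ preserves the valuation and therefore fixes this closure.
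\end{proof}

The two vertices in Lemma \ref{l2} may be far apart, and every path between them may pass over poles. This uniformity is the only property of $Q$ needed in the next section.

\section{Removal of ramification}\label{S3}

\begin{lemma}[Main group-theoretic lemma]\label{l3}
Let $T$ be a set of automorphisms of a connected locally finite graph, closed under inversion and under conjugation by its own elements. Suppose there is a number $\rho$ such that, for every $t\in T$, all orbits of $\langle t\rangle$ have diameter at most $\rho$. Then the group generated by $T$ has finite orbits.
\end{lemma}

This is a variant of Dietzmann's lemma \cite{D}, and it is close to Trofimov's results on bounded automorphisms of graphs \cite{T}. We prove it in Section \ref{S7}.

\medskip\noindent{\bf Proof of Proposition \ref{p1}.}
Let $Z\subset X$ be the finite set of poles. Call a place \emph{exceptional} if its class is contained in $Z$. This property is $G$-invariant. For any other place $P$, Lemma \ref{l2} gives a compact group $I(P)$, the common value of $I_v(P)$ over all $v$ with $\pi_P(v)\notin Z$. We have $gI(P)g^{-1}=I(gP)$. In particular, $I(P)$ is normal in $G_P$.

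We claim that the orbits of all the groups $I(P)$ on $\mathcal G$ have uniformly bounded diameter. If the class of $P$ avoids $Z$, then $I(P)$ fixes every vertex. By Lemma \ref{l1}, the remaining places form finitely many $G$-orbits, so it suffices to treat one such $P$. The group $I(P)$ fixes all vertices outside $\pi_P^{-1}(Z)$. By Lemma \ref{l1} again, $\pi_P^{-1}(Z)$ is a finite union of $G_P$-orbits. Each orbit $I(P)v$ is finite, and $I(P)hv=hI(P)v$ for $h\in G_P$. The claim follows.

Let $K$ be the closed subgroup generated by all the $I(P)$. It is normal in $G$. By Lemma \ref{l3} the orbit $K\iota$ is finite, so $K$ is compact and $KU$ is a compact open subgroup of $G$. Put
$$F_0=\Omega^{KU}\subset F,\qquad E=\Omega^K,$$
and let $X_0$ be the model of $F_0$. The field $E$ is $G$-stable and Galois over $F_0$, with group $KU/K$. Whether a place is exceptional depends only on its point in $X_0$, and there are finitely many exceptional points.

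Let $P$ be a nonexceptional place. The inertia group of $E/F_0$ at $P$ is the image of $KU\cap G_P$ in $KU/K$. The group $KU\cap G_P$ contains $I_\iota(P)$ with finite index, equal to the ramification index of $X\to X_0$ at $\pi_P(\iota)$. In turn, $I_\iota(P)\cap I(P)$ lies in $K$ and has finite index in $I_\iota(P)$. This last index is $1$ when $\pi_P(\iota)\notin Z$.

Hence the inertia groups of $E/F_0$ at nonexceptional places are finite, and they are trivial except over finitely many points of $X_0$. The nontrivial ones form finitely many conjugacy classes. Choose an open normal subgroup of the profinite group $KU/K$ that meets each of them trivially, and let $F_1\subset E$ be its fixed field. Let $Y\subset X_1$ be the set of nonexceptional points. Then $E/F_1$ is unramified over $Y$.

For $g\in G$ we have $F_1\cdot gF_1\subset E$, so $p_1$ is unramified over $Y$. Applying this to $g^{-1}$ gives the same for $p_2$. Finally, $p_1^{-1}(Y)=p_2^{-1}(Y)$ because $g$ preserves the set of exceptional places. \qed

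\medskip
Write $Y=\Pi\backslash D$, where $D$ is $\PP$, $\C$ or $\HH$, and let $w$ be the coordinate on $D$. The formula $Q^0_x=\{w,x\}$ defines a projective connection on $X_1$. It is regular on $Y$ and has poles of order at most $2$ at the punctures. We use Margulis's theorem \cite[Ch.~IX]{Ma}: a Fuchsian group is arithmetic if and only if it has infinite index in its commensurator.

\begin{lemma}\label{l4}
For $g\in G$, every local branch of $p_2\circ p_1^{-1}$ on $Y$ lifts to an automorphism of $D$ that commensurates $\Pi$. The connection $Q^0$ is $G$-invariant. If $G$ is not compact and $D=\HH$, then $\Pi$ is arithmetic.
\end{lemma}

\begin{proof}
The maps $p_1$ and $p_2$ are finite unramified coverings of $Y$ by one connected surface. Composing them with its universal covering gives two universal coverings of $Y$. They differ by an automorphism $\lambda$ of $D$, which commensurates $\Pi$. Since $\lambda$ is a M\"obius map, $Q^0$ is invariant.

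The double coset $\Pi\lambda\Pi$ determines the image of $C_g$ in $X_1\times X_1$. Each such curve accounts for finitely many embeddings $g|_{F_1}$. So a noncompact $G$ gives infinitely many double cosets, and Margulis's theorem applies.
\end{proof}

\section{Projective connections with many symmetries}\label{S4}

\begin{proposition}\label{p2}
If $G_Q$ contains a noncompact group $G$ generated by $U$ and finitely many elements, then $Q$ is flat or arithmetic.
\end{proposition}

\begin{proof}
Apply Proposition \ref{p1} and Lemma \ref{l4}. Since $\Gal(\Omega/F_0)\subset G$, the connection $Q$ is defined on $X_0$.

Suppose first that $Q=Q^0$. If $D\ne\HH$, then $Y$ is $\PP$, $\C$, $\C^*$ or an elliptic curve, and $Q$ is flat. If $D=\HH$, then $\Pi$ is arithmetic. The finite group $\Gal(F_1/F_0)$ preserves $Y$, and its lifts to $\HH$ form a Fuchsian group $\Gamma$ containing $\Pi$ with finite index. Then $X_0$ is the compactification of $\Gamma\backslash\HH$, and the map $X\to X_0$ shows that $Q$ is arithmetic.

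Now suppose that $\eta=Q-Q^0\ne0$. This is a $G$-invariant quadratic differential on $X_1$. Write $\eta=dt^2$ locally. The connection $Q^\eta_x=\{t,x\}$ has coefficients in $\Omega$ and depends only on $\eta$, so it is $G$-invariant. As $G$ fixes no nonconstant function,
$$Q=Q^\eta+c\,\eta,\qquad Q^0=Q^\eta+c_0\,\eta$$
with constants $c$ and $c_0$. The second equality says that $\{w,t\}=c_0$. Hence $w$ is a M\"obius function of $t$ or of some $e^{\kappa t}$. So $dw/dt=p(w)$ for a nonzero polynomial $p$ of degree at most $2$, and $\eta=dw^2/p(w)^2$.

The group $\Pi$ preserves $\eta$. It therefore preserves the set of zeros of the vector field $p(w)\partial_w$ on $\PP$, which has one or two points. So $D\ne\HH$. If $\Pi$ is trivial, then $w\in F_1$, and $dt$ is an invariant differential on the complement of these zeros, which is $\GG_a$ or $\GG_m$. If $\Pi$ is a nontrivial group of translations, then $p$ is constant, and $dt$ is an invariant differential on $\C/\Pi$. In both cases $Q=Q^\eta+c\,\eta$ is flat.
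\end{proof}

\begin{proposition}\label{p3}
Let $U\subset V\subset G_Q$ with $V$ compact. If $Q$ is not flat, then $n=[V:U]$ is at most the right side of (\ref{e4}).
\end{proposition}

\begin{proof}
Let $W$ be the model of $\Omega^V$. Then $Q$ is defined on $W$, and $X\to W$ has degree $n$.

Suppose that $Q$ has a pole of order $m\ge3$ at $b\in W$. At a point above $b$ with ramification index $e$, formula (\ref{e3}) gives a pole of order $e(m-2)+2\ge e+2$. Summing over the fibre gives $n\le\sum_{m_i>2}(m_i-2)$. So we may assume that all poles on $W$ have order at most $2$.

Suppose that a regular point of $X$ lies above $b\in W$, with ramification index $e$. By (\ref{e3}), in a local parameter $x$ at $b$ the coefficient of $x^{-2}$ in $Q_x$ is $(1-e^{-2})/2$. So $e$ depends only on $b$, and we put $\nu(b)=e$. If no regular point lies above $b$, put $\nu(b)=\infty$. The number $r_b$ of regular points above $b$ is at most $n/\nu(b)$. The Riemann--Hurwitz formula gives
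$$2g_X-2+s=n(2g_W-2)+\sum_b(n-r_b)\ \ge\ -n\chi,$$
where $\chi=2-2g_W-\sum_b(1-1/\nu(b))$ is the Euler characteristic of the orbifold $(W,\nu)$. If $\chi<0$, then $\chi\le-1/42$ and the bound follows.

It remains to show that $Q$ is flat when $\chi\ge0$. If $W=\PP$ and $\nu\neq1$ at no more than two points, place them at $0$ and $\infty$. Then $Q_x=c/x^2$, which is flat. Otherwise the orbifold has a finite orbifold covering by $\PP$, $\C^*$ or an elliptic curve. On this covering $Q$ is regular, with poles of order at most $2$ at the punctures. So $Q$ differs from the uniformizing connection by a holomorphic quadratic differential with at most double poles at the punctures. On $\PP$ such a differential vanishes. In the other two cases it is a constant multiple of the square of the invariant differential. Hence $Q$ is flat.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.}
In the flat case the translations of the group extend to automorphisms of $\Omega$ preserving $Q$. In the arithmetic case the correspondences defined by the commensurator do so. In both cases $G_Q$ is not compact.

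Suppose that $Q$ is neither flat nor arithmetic. By Proposition \ref{p2}, every subgroup of $G_Q$ generated by $U$ and finitely many elements is compact. By Proposition \ref{p3}, the index of $U$ in each of them is bounded as in (\ref{e4}). So the same bound holds for $G_Q$, and we take $F_0=\Omega^{G_Q}$. \qed

\medskip\noindent{\bf Proof of the Corollary.}
By Theorem A, the solutions algebraic over $\C\langle y\rangle$ are obtained by applying the algebraic solutions of (\ref{e2}) to $y$. So there are $N(R)$ of them. If $R=\{w,z\}+c\,w'^2$ with $w'$ algebraic, then $u=-w''/(2w')+\sqrt{-c/2}\;w'$ is an algebraic solution of the Riccati equation. The flat case is therefore excluded. In the arithmetic case $\PP$ dominates the compactification of $\Gamma\backslash\HH$, which must then have genus zero. This is Example \ref{x2}. \qed

\section{Equations of arbitrary order}\label{S5}

We prove Theorem \ref{t2}. Put $L=\C\langle y\rangle$ and $F=L\cap\Omega$, let $X$ be the model of $F$, and let $n\geq1$ be the transcendence degree of $L$ over $\C$. Let $G$ consist of the restrictions to $\Omega$ of those differential automorphisms of $\overline L$ over $\C$ that preserve $\Omega$.

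The fields $L$ and $\Omega$ are linearly disjoint over $F$, so $U\subset G$. If $y_1\in\Omega$ has the same type as $y$, the isomorphism $L\to\C\langle y_1\rangle$ extends to such an automorphism of $\overline L$. Hence $G$ is not compact.

Let $V^k$ be the Zariski closure of the $k$-jet of $y$ in the variety of $k$-jets of parametrized curves in $X$. For $k\ge n$ its function field is $L$. Since $F$ is algebraically closed in $L$, the fibre $V^k_x$ over a general point $x\in X$ is irreducible. A general branch of a correspondence from $G$, taking $x$ to $x_1$, maps $V^k_x$ onto $V^k_{x_1}$.

The variety $V^n$ is a hypersurface $A=0$, with $A\in F[y',\dots,y^{(n)}]$ irreducible. Let $\xi_v$ be the prolongation to jets of a vector field $v(y)\partial_y$. On $V^n$ we can write
\begin{equation}\label{e5}
\xi_vA=\sum_\beta(\Lambda_\beta v)\,e_\beta ,
\end{equation}
where $\Lambda_\beta\in F[\partial_y]$ and the finitely many $e_\beta\in L$ are linearly independent over $F$. The $e_\beta$ remain linearly independent over $\C$ on a general fibre. The coefficient of $v^{(n)}$ in (\ref{e5}) is $y'^n\,\partial A/\partial y^{(n)}\ne0$, so some $\Lambda_\beta$ is nonzero. Let $\Lambda$ be the monic generator of the left ideal generated by the $\Lambda_\beta$, and let $m$ be its order.

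\begin{lemma}\label{l5}
We have $m\ge1$.
\end{lemma}

\begin{proof}
Otherwise $1=\sum M_\beta\Lambda_\beta$, where the operators $M_\beta$ have order at most $h$, say. Put $k=n+h$. Write $x\sim x_1$ if some invertible $k$-jet from $x$ to $x_1$ maps $V^k_x$ onto $V^k_{x_1}$. This relation is constructible. It contains the general points of infinitely many curves, because $G$ is not compact. So it contains a Zariski open subset of $X\times X$.

Hence there is a holomorphic family $\gamma_\epsilon$ of such jets with a fixed source, whose target starts at a general point $x_1$ and moves with nonzero velocity. Differentiate $\gamma_\epsilon\circ\gamma_0^{-1}$ at $\epsilon=0$. We obtain the $k$-jet at $x_1$ of a vector field $v$ such that $v(x_1)\ne0$ and $\xi_v$ is tangent to $V^k$ along $V^k_{x_1}$.

The prolongation $\xi_v$ commutes with the total derivative. So the total derivatives of (\ref{e5}) of order $i\le h$ vanish on $V^k_{x_1}$. The $i$-th one equals $y'^i\sum_\beta(\partial_y^i\Lambda_\beta v)e_\beta$ plus terms linear in the $\partial_y^l\Lambda_\beta v$ with $l<i$. By induction on $i$, all the $\partial_y^i\Lambda_\beta v$ with $i\le h$ vanish at $x_1$. Then $v(x_1)=0$, which is a contradiction.
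\end{proof}

Near a general point, the solutions of $\Lambda v=0$ are exactly the vector fields whose prolongations are tangent to $V^n$. They form a Lie algebra of dimension $m$, which is preserved by the branches of $G$. By Lie's theorem \cite[Ch.~2]{O}, we have $m\le3$, and in a suitable local coordinate $s$ this algebra is spanned by the first $m$ of the fields $\partial_s$, $s\partial_s$, $s^2\partial_s$. The coordinate $s$ is unique up to an affine map if $m\le2$, and up to a M\"obius map if $m=3$.

If $m\le2$, the coefficient of $\partial_y^{m-1}$ in $\Lambda$ is $s_{yy}/s_y$. If $m=3$, the coefficient of $\partial_y$ is $2\{s,y\}$. In all cases $Q_y=\{s,y\}$ lies in $F$ and defines a $G$-invariant projective connection. By Theorem \ref{t1} it is flat or arithmetic.

Put $c=\{y,t\}+Q_y\,y'^2\in L$. By (\ref{e3}), this element does not change when $y$ is replaced by another nonconstant element of $\Omega$. So it is fixed by all the automorphisms of $\overline L$ considered above. Suppose that the type of $y$ is minimal and $c\notin\C$. Then $y$ is algebraic over $\C\langle c\rangle$ and has a finite orbit, which is false. Hence $c\in\C$.

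Finally, suppose that $Q$ is flat. Then $\{w,t\}+c_1w'^2=c$ for a constant $c_1$. Put $s=e^{\kappa w}$ with $\kappa^2=-2c_1$, or $s=w$ if $c_1=0$. Then $\{s,t\}=c$, so $s$ is a M\"obius function of $t$ or of an exponential of $t$. Thus $w'$ is a rational function of $t$ or of this exponential, with constant coefficients. Moreover, $y$ is algebraic over a point of a one-dimensional algebraic group whose logarithmic derivative is $w'$. So the type of $y$ is analysable in the constants, and it is not orthogonal to them. \qed

\section{The equations of Schr\"oder, B\"ottcher and Abel}\label{S6}

The functions listed in Theorem \ref{t3} are differentially algebraic. This property is preserved by composition, inversion and algebraic operations, so the conditions are sufficient. We prove that they are necessary.

Let $\mathcal P$ be the field of formal Puiseux series in $z$, and regard $\Omega$ as a subfield of it. Put $\mathcal K=\mathcal P$ in cases (S) and (A), and $\mathcal K=\mathcal P(\log\sigma)$ in case (B). Composition with $f$ extends to an automorphism $f^*$ of $\mathcal K$, given by
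$$\text{(S)}\ \ \sigma^r\mapsto e^{r\log a}\sigma^r,\qquad\text{(B)}\ \ \sigma^r\mapsto\sigma^{dr},\ \ \log\sigma\mapsto d\log\sigma,\qquad\text{(A)}\ \ z^r\mapsto z^r(f/z)^r .$$
It restricts to an automorphism $g$ of $\Omega$.

The fixed field of $f^*$ is $\C$. In case (S) this holds because $a$ is not a root of unity. In case (B) an invariant series in $\sigma$ with coefficients in $\C(\log\sigma)$ can involve only the exponent $0$, and an invariant element of $\C(\log\sigma)$ is constant. In case (A), write $f=z+\beta z^{k+1}+\dots$ with $\beta\neq0$. If $\alpha z^r$ is the first nonconstant term of a series $h$, then $f^*h-h$ begins with $\alpha r\beta z^{r+k}\ne0$.

Put $t=\log\sigma$, $t=\log\log\sigma$ or $t=\sigma$ in the cases (S), (B), (A) respectively, and put $u=dt/dz\in\mathcal K$. The differential $dt$ is $f^*$-invariant. Every invariant differential in $\mathcal K\,dz$ is therefore a constant multiple of $dt$.

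\begin{lemma}\label{l6}
If $\sigma$ is differentially algebraic, then $\{t,z\}+c\,u^2\in\Omega$ for some $c\in\C$.
\end{lemma}

For rational $f$ an analogous statement follows from Casale's description of Galois groupoids \cite{Ca}. We give a direct argument.

\begin{proof}
Let $n\ge1$ be least such that $u,u',\dots,u^{(n-1)}$ are algebraically dependent over $\Omega$. Put $L=\Omega(u,u',u'',\dots)$, and let $\delta\colon L\to M$ be the universal derivation over $\Omega$. The derivation $d/dz$ acts on $M$ and commutes with $\delta$. Put
$$\partial=u^{-1}\frac d{dz},\qquad\theta_0=\frac{\delta u}u,\qquad\theta_{k+1}=\partial\theta_k .$$
Then $\theta_k$ is $u^{-k-1}\delta u^{(k)}$ plus a combination of the preceding forms. So $\theta_0,\dots,\theta_{n-2}$ is a basis of $M$, and there is a unique relation
\begin{equation}\label{e6}
\theta_{n-1}+a_{n-2}\theta_{n-2}+\dots+a_0\theta_0=0,\qquad a_k\in L .
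\end{equation}
Since $f^*u=u/f'$, the map $f^*$ preserves $L$, commutes with $\partial$ and fixes $\theta_0$. By uniqueness it fixes the $a_k$, so they are constants.

The same formulas define forms $\theta_0,\dots,\theta_{n-1}$ on the space over $\Omega$ with coordinates $u\neq0,u',\dots,u^{(n-1)}$. We view it as the space of $n$-jets of invertible functions $t$ vanishing at the base point. For a polynomial $v(s)$ with $v(0)=0$, the substitution $t\mapsto t+\epsilon v(t)$ defines a vector field $\xi_v$ on this space, and $\theta_k(\xi_v)=v^{(k+1)}(0)$. Up to sign, $[\xi_{v_1},\xi_{v_2}]$ is the field associated with $v_1v_2'-v_2v_1'$.

Consider the hypersurface whose generic point is our jet. By (\ref{e6}), $\xi_v$ is tangent to it if and only if
$$\ell(v):=v^{(n)}(0)+\sum_{k\le n-2}a_kv^{(k+1)}(0)=0 .$$
So the kernel of $\ell$ is closed under the bracket.

If $n\ge4$, the kernel contains elements $s^2+\alpha s^n$ and $s^{n-1}+\beta s^n$. Their bracket is $(n-3)s^n$ modulo $s^{n+1}$, which is not in the kernel. Hence $n\le3$.

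If $n=3$, the kernel contains $s+\alpha s^3$ and $s^2+\beta s^3$, where $6\beta+2a_1=0$. Their bracket is $s^2+2\beta s^3$ modulo $s^4$. So also $12\beta+2a_1=0$. Thus $a_1=0$ and $\theta_2=-a_0\theta_0$. If $n=2$, then $\theta_1=-a_0\theta_0$ and $\theta_2=a_0^2\theta_0$. If $n=1$, then $M=0$.

In every case $\theta_2+2c\,\theta_0=0$ for a constant $c$. Now $\delta(u'/u)=u\theta_1$, and so
$$\delta\bigl(\{t,z\}+c\,u^2\bigr)=u^2(\theta_2+2c\,\theta_0)=0 .$$
The element in parentheses on the left is therefore algebraic over $\Omega$, and it lies in $\Omega$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t3}.}
Lemma \ref{l6} gives a projective connection with $Q_z=\{t,z\}+cu^2$. It is $g$-invariant because $dt$ is. Put $F=\C(z,Q_z)$, and let $G$ be generated by $U$ and $g$. The iterates of $f$ are distinct, so $G$ is not compact.

Apply Proposition \ref{p1} and Lemma \ref{l4}. The valuation of $\mathcal P$ gives a place fixed by $g$. Let $b$ be its point on $X_1$. Then $g$ defines a branch of $C_g$ fixing $b$. If $\Pi$ is trivial, $g$ acts on $X_1=\PP$ as a M\"obius map, and we take $Y=D=\PP$.

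\emph{Case 1: $b\in Y$.} A local inverse of $D\to Y$ gives a series $w\in\mathcal P$, with value $w_0\in D$ at $z=0$. We have $f^*w=\lambda(w)$ for an automorphism $\lambda$ of $D$ fixing $w_0$. Since $w$ is nonconstant, $\lambda$ is not the identity.

Suppose that $\lambda$ is parabolic. Then $D=\PP$, so $w$ is algebraic. Some M\"obius function $\hat w$ of $w$ satisfies $f^*\hat w=\hat w+1$, and so $d\hat w$ is a nonzero constant multiple of $dt$. In cases (S) and (B) the form $dt$ has no primitive in $\mathcal P$. So we are in case (A), and $\sigma$ is algebraic.

Otherwise some M\"obius function $\hat w$ of $w$ vanishes at $w_0$ and is multiplied by a constant under $f^*$. If $D=\C$, we take $\hat w=w-w_0$. Then $d\hat w/\hat w$ is a nonzero constant multiple of $dt$. This is impossible in case (A), where $dt$ has a multiple pole, and in case (B), where $u\notin\mathcal P$. In case (S) it gives $\hat w=\alpha\sigma^r$ with $r\in\Q_{>0}$.

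Now $z$ is algebraic over $F_1$, whose elements are $\Pi$-invariant functions of $w$. If $\Pi$ is trivial, $\sigma$ is algebraic. If $Y$ is $\C^*$, an elliptic curve or hyperbolic, we get the three functions of part 1 respectively. In the hyperbolic case $\Pi$ is arithmetic by Lemma \ref{l4}.

\emph{Case 2: $b\notin Y$.} If $Y=\C^*$, let $q\in\Omega$ be the coordinate vanishing at $b$. The correspondence is \'etale on $\C^*$, so $f^*q=\beta q^e$ with $\beta\in\C^*$ and $e\in\Q_{>0}$.

Otherwise $D=\HH$, and $\Pi$ is an arithmetic group with a cusp. After a conjugation, $\Pi$ is commensurable with $\mathrm{PSL}_2(\mathbf Z)$ and $b$ is the cusp $\infty$. Put $q=e^{2\pi iw}\in\mathcal P$, so that $j(q)\in\Omega$. Near the cusp the branch lifts to an element of the commensurator $\mathrm{PGL}_2^+(\Q)$ fixing $\infty$. So again $f^*q=\beta q^e$, and now $\beta$ is a root of unity.

In both situations, comparing valuations gives $e=d$. In case (A) the map $f^*$ preserves leading terms, so $f^*q=q$, which is impossible. In cases (S) and (B) the forms $dq/q$ and $d\sigma/\sigma$ are both multiplied by $d$ under $f^*$. Their ratio is therefore constant, and $q=\alpha\sigma^r$ with $r\in\Q_{>0}$.

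If $Y=\C^*$, then $\sigma$ is algebraic. If $D=\HH$, case (S) is excluded, because there $\beta=e^{r\log a}$ is not a root of unity. In case (B) we obtain part 2. \qed

\section{Proof of the main group-theoretic lemma}\label{S7}

Fix a vertex $v$. Let $B$ and $B'$ be the balls of radii $\rho$ and $2\rho$ about it. Every $t\in T$ maps $B$ into $B'$. Let $k$ be the number of maps from $B$ to $B'$.

Let $v'=t_1\cdots t_mv$, with $t_i\in T$ and $m$ as small as possible. We show that $m<k\,|B|$. Suppose not. Then at least $|B|$ of the letters $t_i$ have the same restriction to $B$. Let $t$ be one of them. The orbit of $v$ under $t$ lies in $B$, so its length $r$ is at most $|B|$.

Choose $r$ of these letters. The identity $ab=(aba^{-1})a$ lets us move them to the right end of the word, while the other letters are replaced by conjugates that still lie in $T$. Each chosen letter agrees with $t$ on the $t$-orbit of $v$. So their product sends $v$ to $t^rv=v$. Deleting them leaves a word of length $m-r$ that takes $v$ to $v'$. This contradicts the choice of $m$.

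Each letter moves every vertex by at most $\rho$. So the orbit of $v$ lies in the ball of radius $\rho k\,|B|$ about $v$, which is finite. \qed

\end{document}
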